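\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\et}{\text{\'et}}
\DeclareMathOperator{\Kt}{Kt}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ver}{Vert}
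\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coker}{coker}

\title{A complete curve for the global Kottwitz gerbe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every number field $F$ we construct a complete curve, in the sense of Fargues and Fontaine, whose $G$-bundles are classified by Kottwitz's global set $B(F,G)$ for all reductive groups $G$. Its residue fields are algebraically closed, its fundamental group is the absolute Galois group of $F$, and its function field is $C_1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and overview}
Kottwitz \cite{Kot} attaches a Galois gerbe to every local or global field $F$. Its representations form a semisimple Tannakian category $\Kt_F$, and its cohomology with values in a linear algebraic group $G$ is a set $B(F,G)$ containing $H^1(F,G)$. When $F$ is $p$-adic, $\Kt_F$ is the category of isocrystals and these objects have a geometric meaning. Fargues and Fontaine \cite{FF} constructed a one-dimensional scheme over $F$, not of finite type, which behaves like a complete curve and whose vector bundles are classified by isocrystals. Fargues \cite{Far} proved that its $G$-bundles are classified by $B(F,G)$ (see also \cite{Ans}). This is the starting point of the geometrization of the local Langlands correspondence \cite{FS}.

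For a number field, $\Kt_F$ is defined using Tate's canonical classes \cite{Tate}. Scholze drew attention to this category in \cite[\S 9]{Sch}, and he has hypothesized that there is a global analogue of the Fargues--Fontaine curve (see the introduction of \cite{Clausen}). Clausen \cite{Clausen} constructs a candidate for the homotopy type of its space of closed points. Over global function fields more is known: $\Kt_F$ is the category of isoshtukas \cite{Iak}, and Li-Huerta \cite{LH} defines a moduli stack of $G$-bundles on a global curve by descent, without defining the curve itself. To our knowledge it has remained open whether any curve over a number field has its bundles classified by the Kottwitz gerbe, even for $G=\GL_n$.

We show that such curves exist. Following \cite[Ch.~5]{FF}, a \emph{complete curve} is a connected, separated, regular, noetherian scheme of dimension one, with a positive integer degree assigned to each closed point, such that principal divisors have degree zero. The Picard group of our curve has to be $B(F,\Gm)=\Z[V_F]_0$, the group of formal sums of places of $F$ whose coefficients add up to zero. We may prescribe its degree map, for instance as the coefficient of a chosen place. This choice gives a slope grading on $\Kt_F$.

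\begin{thm}\label{thm:main}
Let $F$ be a number field and $\deg\colon\Z[V_F]_0\to\Z$ a surjective homomorphism. There are a complete curve $X$ over $F$ and an exact $F$-linear tensor functor $\mc V$ from $\Kt_F$ to the category $\Bun(X)$ of vector bundles on $X$ with the following properties.
\begin{enumerate}
\item We have $H^0(X,\OO)=F$. Every closed point has degree one and an algebraically closed residue field.
\item The functor $\mc V$ is bijective on isomorphism classes. For each $\mu\in\Q$ it is an equivalence between objects of slope $\mu$ and semistable bundles of slope $\mu$. These bundles have no $H^1$ if $\mu\geq0$.
\item Every smooth projective rationally connected variety over the function field $\mc K$ of $X$ has a rational point. In particular, $\mc K$ is a $C_1$ field.
\end{enumerate}
\end{thm}

From this we deduce the global form of Fargues' theorem and compute the cohomology of $X$.

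\begin{thm}\label{thm:G}
Let $X$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item For every reductive group $G$ over $F$, connected or not, $\mc V$ induces a bijection
\[
B(F,G)\xrightarrow{\ \sim\ }H^1_{\et}(X,G).
\]
\item The map $\pi_1(X)\to\mathrm{Gal}(\ov F/F)$ is an isomorphism.
\item For every finite extension $K/F$, the group $H^i_{\et}(X_K,\Gm)$ is $K^\times$ for $i=0$, is $\Z[V_K]_0$ for $i=1$, and vanishes for $i\geq2$.
\end{enumerate}
\end{thm}

These theorems settle the existence question for schemes. Our curve depends on many choices and carries no analytic structure, and we do not claim that it is the canonical object that Scholze has in mind. In particular, we do not construct maps from the local curves to $X$. Proposition \ref{prop:local} shows that no curve which is a scheme can receive compatible maps from all of them.

We obtain $X$ from the points of codimension at most one in a tower of smooth varieties
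\[
\cdots\to Y_2\to Y_1\to Y_0=\mathbb P^1_F .
\]
Each $Y_n$ is geometrically simply connected, and its gerbe of universal torsors is a quotient of the Kottwitz gerbe. A step in the tower adjoins a generic solution to one problem, such as factoring a divisor, splitting an extension, or decomposing a stable bundle. This usually creates new line bundles, and so changes the gerbe. The main point is that Tate's theorem lets us identify the new line bundles with characters of the band of the Kottwitz gerbe, in such a way that effective divisors keep positive degree. The identification is then realized by passing to a torsor. Towers of generic solutions are familiar from the work of Claborn on class groups \cite{Claborn} and of Merkurjev on quadratic forms \cite{Mer}. Universal torsors and their obstruction class are due to Colliot-Th\'el\`ene and Sansuc \cite{CTS}.

\subsection{Preliminary notation}
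We use the following conventions.
\begin{itemize}
\item $F$ is a number field and $\Gamma=\mathrm{Gal}(\ov F/F)$. A bar denotes base change to $\ov F$. The set of all places of a number field $K$ is $V_K$.
\item A \emph{lattice} is a finitely generated free abelian group with a continuous action of $\Gamma$. The torus with character lattice $\Lambda$ is $D_\Lambda$.
\item A \emph{variety} is smooth, quasi-projective and geometrically connected. An open subset is \emph{big} if its complement has codimension at least two.
\item A \emph{fibration} is a smooth morphism of varieties with big image. A composite of fibrations is a fibration.
\item If $P\to Y$ is a torsor under a torus $D$ over an $\ov F$-variety, we use the exact sequence \cite[Proposition 6.10]{San}
\begin{equation}\label{eq:sansuc}
1\to\OO(Y)^\times\to\OO(P)^\times\to X^*(D)\to\Pic(Y)\to\Pic(P)\to0.
\end{equation}
\end{itemize}

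\tableofcontents

\section{Construction of the curve}

\subsection{The Kottwitz class}
For $K/F$ finite Galois put $M_K=\Z[V_K]_0$. If $K\subset L$, the map $v\mapsto\sum_{w\mid v}[L_w:K_v]\,w$ embeds $M_K$ in $M_L$. Let $M$ be the union of the $M_K$. One has $N_{K/F}(M_K)=M_F$, so $\deg$ extends uniquely to a $\Gamma$-invariant homomorphism $\deg\colon M\to\Q$. Fix $m_1\in M_F$ of degree one.

The Kottwitz gerbe is banded by the pro-torus with character group $M$. An object of $\Kt_F$ has \emph{slope} $\mu$ if all its weights have degree $\mu$. An equivariant map $\rho\colon\Lambda\to M$ from a lattice pushes the gerbe out to a class in $H^2(F,D_\Lambda)$, which we denote by $\rho^*\alpha$. For a sublattice $\Lambda\subset M$ we write $\alpha_\Lambda$ for this class and $\mc E_\Lambda$ for the quotient gerbe. The arithmetic input of the paper is Tate's theorem (\cite{Tate}, see also \cite{Kot}): if $K$ splits $\Lambda$, then $\rho\mapsto\rho^*\alpha$ induces an isomorphism
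\begin{equation}\label{eq:tate}
\Hom_\Gamma(\Lambda,M_K)/N_{K/F}\Hom(\Lambda,M_K)\xrightarrow{\ \sim\ }H^2(K/F,D_\Lambda(K))\subset H^2(F,D_\Lambda).
\end{equation}

\begin{lem}\label{lem:tate}
\begin{enumerate}
\item An element $m\in M^\Gamma$ satisfies $m^*\alpha=0$ in $\Br(F)$ if and only if $m\in M_F$.
\item Let $\Lambda\subset M$ be a lattice, and let $\Lambda\subset\Lambda'$ be an inclusion of lattices with torsion-free cokernel. If $e\in H^2(F,D_{\Lambda'})$ maps to $\alpha_\Lambda$, then the inclusion of $\Lambda$ extends to an equivariant map $\rho\colon\Lambda'\to M$ with $\rho^*\alpha=e$.
\item A Tannakian category with the same band as $\Kt_F$, and with class $\alpha_\Lambda$ for every lattice $\Lambda\subset M$, is equivalent to $\Kt_F$ compatibly with the bands.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is \eqref{eq:tate} for $\Lambda=\Z$.

For (2), take $K$ so large that it splits $\Lambda'$ and $e$, and that $\Lambda\subset M_K$. By \eqref{eq:tate} we have $e=\rho_0^*\alpha$ for some $\rho_0\colon\Lambda'\to M_K$, and $\rho_0|_\Lambda$ is the inclusion plus $N_{K/F}(h)$ for some $h\in\Hom(\Lambda,M_K)$. Extend $h$ to a homomorphism of groups $h'\colon\Lambda'\to M_K$ and put $\rho=\rho_0-N_{K/F}(h')$.

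For (3), let $S$ be a finite $\Gamma$-stable set of places of $K$ such that every decomposition group in $\mathrm{Gal}(K/F)$ is that of a place in $S$. The lattices $\Lambda=\Z[S]_0$ are cofinal in $M$. The sequence $0\to\Lambda\to\Z[S]\to\Z\to0$ identifies $H^1(F,D_\Lambda)$ with the group of classes in $\Br(F)$ that are split by the decomposition field of each $w\in S$. Every place of $F$ has an extension of local degree one to one of these fields. Such a class is therefore locally trivial, hence zero. So the given category and $\Kt_F$ are equivalent at each level $\Lambda$, by an equivalence that is unique up to isomorphism. These equivalences glue along a cofinal sequence.
\end{proof}

\subsection{Models}
Let $Y$ be an $F$-variety such that $\OO(\ov Y)=\ov F$ and $\Lambda_Y:=\Pic(\ov Y)$ is a lattice. We use the same letter for an element of $\Lambda_Y$ and for a line bundle in its class.

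\begin{defn}
The category $\mc T(Y)$ is defined as follows.
\begin{itemize}
\item An object is a vector bundle $E$ on $Y$ with a decomposition $\ov E=\bigoplus_{\lambda\in\Lambda_Y}E_\lambda$, where $E_\lambda$ is a direct sum of copies of $\lambda$ and $\gamma(E_\lambda)=E_{\gamma\lambda}$ for $\gamma\in\Gamma$.
\item A morphism is a map of bundles that preserves the decompositions.
\end{itemize}
\end{defn}

Every $\lambda$ occurs in some object, as one sees by pushing forward from a finite extension of $F$. After extension of scalars to $\ov F$, a choice of line bundles representing a basis of $\Lambda_Y$ identifies $\mc T(Y)$ with $\Lambda_Y$-graded vector spaces. Thus $\mc T(Y)$ is a semisimple Tannakian category banded by $D_{\Lambda_Y}$. Let $\mc E_Y$ be its gerbe of fiber functors and $e(Y)\in H^2(F,D_{\Lambda_Y})$ its class. This is the gerbe of universal torsors of \cite{CTS}. Pullback of bundles shows that $e(Z)$ maps to $e(Y)$ for any morphism $Z\to Y$ of such varieties.

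The forgetful functor is a morphism $Y\to\mc E_Y$. Over $\ov F$ it classifies a $D_{\Lambda_Y}$-torsor $\wh Y\to\ov Y$, for which the line bundle attached to a character $\lambda$ has class $\lambda$.

\begin{defn}\label{def:model}
A \emph{model} is a variety $Y$ as above, with a $\Gamma$-invariant homomorphism $\deg\colon\Lambda_Y\to\Q$, such that
\begin{itemize}
\item $\ov Y$ is simply connected;
\item every nonzero effective divisor on $\ov Y$ has positive degree.
\end{itemize}
A \emph{marked model} is a model with an equivariant, degree-preserving embedding $\Lambda_Y\subset M$ such that $m_1\in\Lambda_Y$ and $e(Y)=\alpha_{\Lambda_Y}$. A \emph{refinement} of $Y$ is a fibration of marked models $Y'\to Y$ for which pullback is an inclusion of sublattices of $M$.
\end{defn}

For example, $\mathbb P^1_F$ with $\OO(1)=m_1$ is a marked model, and a big open subset of a marked model is a refinement of it. We record three consequences of the definition.

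First, the positivity condition says that $H^0(\ov Y,\lambda)=0$ whenever $\lambda\neq0$ and $\deg\lambda\leq0$.

Second, say that an object of $\mc T(Y)$ has slope $\mu$ if all its weights have degree $\mu$. There are no nonzero maps between non-isomorphic line bundles of equal degree. Hence the objects of slope $\mu$ form the \emph{full} subcategory of bundles $E$ on $Y$ such that $\ov E$ is a sum of line bundles of degree $\mu$.

Third, the line bundles on $Y$ are the objects of rank one of $\mc T(Y)$. For a marked model, Lemma \ref{lem:tate}(1) gives $\Pic(Y)=\Lambda_Y\cap M_F$. So $Y$ has a line bundle of degree one, and the degree of a prime divisor of $Y$ is a positive integer.

\subsection{Changing the Picard group}

\begin{prop}\label{prop:change}
Let $Y$ be a model and $\Lambda\subset M$ a lattice containing $m_1$. Let $\rho\colon\Lambda_Y\to\Lambda$ be an equivariant, degree-preserving map with $\rho^*\alpha=e(Y)$. Then there are a marked model $Y'$ with $\Lambda_{Y'}=\Lambda$ and a fibration $Y'\to Y$ that induces $\rho$.
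\end{prop}

\begin{proof}
The equality of classes gives a morphism of gerbes $\mc E_\Lambda\to\mc E_Y$ inducing $\rho$. The lattice $\Lambda$ has a finite $\Gamma$-stable generating set consisting of elements of positive degree, since we may add multiples of $m_1$ to any generators. Choose a representation $V$ of $\mc E_\Lambda$ whose weights are these elements, each with multiplicity at least two. In its total space, let $\mathbb V^\circ$ be the open substack where every weight component is nonzero, and put
\[
Y'=Y\times_{\mc E_Y}\mathbb V^\circ .
\]
Over $\ov F$ we have $\mathbb V^\circ=V^\circ/D_\Lambda$, where $V^\circ=\prod_\lambda(V_\lambda\smallsetminus0)$. This is a torsor under a torus over $\prod_\lambda\mathbb P(V_\lambda)$, so $\mathbb V^\circ$ is a variety. The map $Y'\to Y\times\mathbb V^\circ$ is a $D_{\Lambda_Y}$-torsor, so $Y'$ is a variety too. Geometrically
\[
\ov{Y'}=(\wh Y\times V^\circ)/D_\Lambda,
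\]
which shows that $Y'\to Y$ is smooth and surjective.

By \eqref{eq:sansuc}, $\wh Y$ has trivial Picard group and only constant units. Its fundamental group is a quotient of that of a torus, hence abelian, and so it is trivial by Kummer theory. The same three properties hold for $\wh Y\times V^\circ$. It follows that $\ov{Y'}$ is simply connected and, by \eqref{eq:sansuc} again, that $\Pic(\ov{Y'})=\Lambda$. Pullback along $Y'\to\mc E_\Lambda$ matches characters with their line bundles, and $Y'\to Y$ induces $\rho$.

Since $V^\circ$ is big in $V$, we have
\[
H^0(\ov{Y'},\lambda)=\bigoplus_{\rho(\kappa)+\nu=\lambda}H^0(\ov Y,\kappa)\otimes(\Sym V^\vee)_{-\nu}.
\]
In a nonzero term, each of $\kappa$ and $\nu$ is either zero or of positive degree. For $\deg\lambda\leq0$ only the constants survive. Thus $Y'$ is a model. The functor $\Rep(\mc E_\Lambda)\to\mc T(Y')$ is the identity on bands, so $e(Y')=\alpha_\Lambda$.
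\end{proof}

\begin{rem}
The map $\rho$ need not be injective or surjective. For surjective $\rho$, the functor $\mc T(Y)\to\mc T(Y')$ is a quotient in the sense of Milne \cite{Mil}, obtained by passing to modules over an algebra graded by $\ker\rho$. Bertoloni Meli and Dillery \cite[\S 2.3]{BMD} use this operation to cut down the band of a category of isocrystals.
\end{rem}

\subsection{Admissible fibrations}
From now until \S\ref{sec:limit}, $Y$ is a marked model.

\begin{defn}
A fibration $f\colon Z\to Y$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] $\ov Z$ is simply connected;
\item[(A2)] the cokernel of $f^*\colon\Lambda_Y\to\Pic(\ov Z)$ is a lattice with no nonzero $\Gamma$-invariants;
\item[(A3)] $H^0(\ov Z,f^*\lambda)=H^0(\ov Y,\lambda)$ whenever $\deg\lambda\leq0$.
\end{itemize}
\end{defn}

Condition (A3) implies that $\OO(\ov Z)=\ov F$. Applied to whichever of $\pm\lambda$ has degree $\leq 0$, it also shows that $f^*$ is injective.

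\begin{prop}\label{prop:admissible}
If $Z\to Y$ is admissible, then some refinement of $Y$ factors through a fibration to $Z$.
\end{prop}

\begin{proof}
By (A2), $\Lambda_Z$ is a lattice and the degree extends uniquely to a $\Gamma$-invariant map $\Lambda_Z\to\Q$. Suppose that a nonzero effective divisor on $\ov Z$ has degree $\leq0$. The sum of its conjugates has an invariant class, which by (A2) is $f^*\lambda$ for some $\lambda$ of degree $\leq0$. By (A3), this sum is the divisor of a nonzero constant, which is absurd. So $Z$ is a model.

Lemma \ref{lem:tate}(2) extends the marking of $Y$ to a map $\rho\colon\Lambda_Z\to M$ with $\rho^*\alpha=e(Z)$. It preserves degrees, by the uniqueness of the invariant extension. Now apply Proposition \ref{prop:change}.
\end{proof}

The next lemma is used to check (A1) and (A2). Let $f\colon Z\to Y$ be a fibration whose generic fiber is geometrically connected, and let $Z_\eta$ be its fiber over $\ov F(Y)$. Let $\Ver(f)$ be the group of divisors on $\ov Z$ with no component dominating $\ov Y$, modulo pullbacks of divisors on $\ov Y$.

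\begin{lem}\label{lem:fib}
\begin{enumerate}
\item If the geometric generic fiber of $f$ is simply connected, so is $\ov Z$.
\item There is an exact sequence $\OO(Z_\eta)^\times\to\Ver(f)\to\coker f^*\to\Pic(Z_\eta)\to0$.
\item $\Ver(f)$ is a lattice. It has no nonzero invariants if $f^{-1}(x)$ is irreducible for every prime divisor $x$ of $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), a connected \'etale cover of $\ov Z$ comes generically from a finite extension of $\ov F(Y)$. This extension is unramified in codimension one because $f$ is a fibration, so it is trivial by purity. Part (2) is the localization sequence for divisors.

For (3), only finitely many prime divisors of $\ov Y$ have reducible preimage. The preimages are reduced, so each contributes a free group $\Z^r/\Z(1,\dots,1)$. Under the last hypothesis every $\Gamma$-invariant vertical divisor is a pullback, so $(\Ver(f)\otimes\Q)^\Gamma=0$.
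\end{proof}

\subsection{Divisors}
Let $x$ be a prime divisor of $Y$, with function field $k(x)$ and canonical section $t\in H^0(Y,\OO(x))$.

\begin{lem}\label{lem:factor}
If $\deg x>1$, there is a refinement on which the preimage of $x$ is reducible.
\end{lem}

\begin{proof}
Write $\OO(x)=L_1\otimes L_2$ with $\deg L_1=1$, so that $\deg L_2>0$. Put
\[
Z=\{(t_1,t_2)\in L_1\oplus L_2:\ t_1t_2=t,\ (t_1,t_2)\neq0\}.
\]
The open set $\{t_i\neq0\}$ is the $\Gm$-torsor of $L_i$, so $f\colon Z\to Y$ is a fibration. Intersecting the algebras of functions on these two sets gives
\[
f_*\OO_Z=\OO\oplus\bigoplus_{j>0}(L_1^{-j}\oplus L_2^{-j}),
\]
which proves (A3).

The generic fiber is $\Gm$. If $x$ has $r$ geometric components, each has two components above it, cut out by $t_1$ and $t_2$. So $\Ver(f)=\Z^r$, and Lemma \ref{lem:fib}(2) gives $\coker f^*=\Z^r/\Z(1,\dots,1)$. Since $\Gamma$ permutes the $r$ components transitively, (A2) holds.

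The group $\pi_1(\ov Z)$ is a quotient of the fundamental group of a $\Gm$-torsor over $\ov Y$, so it is abelian. As $\ov Z$ has constant units and torsion-free Picard group, (A1) follows from Kummer theory. The divisor $f^{-1}(x)$ is reducible, and we conclude by Proposition \ref{prop:admissible}.
\end{proof}

\begin{lem}\label{lem:root}
Let $P\in k(x)[u]$ be monic and irreducible. There is a refinement such that $P$ has a root in the function field of every component of the preimage of $x$.
\end{lem}

\begin{proof}
Lift $P$ to $\widetilde P=u^d+a_1u^{d-1}+\dots+a_d$ with $a_j\in\OO_{Y,x}$. Choose an effective divisor $A$ on $Y$, not containing $x$, so large that $a_j\in H^0(Y,\OO(jA))$ and that $L=\OO(dA-x)$ has positive degree. The discriminant of $\widetilde P$ is a section of $\OO(d(d-1)A)$ that does not vanish identically on $x$. After passing to a big open subset, it vanishes nowhere on $x$. Put
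\[
Z=\{(u,w)\in\OO(A)\oplus L:\ \widetilde P(u)=tw\}.
\]
Then $f\colon Z\to Y$ is smooth and surjective. It is an $\mathbb A^1$-bundle away from $x$, and its fiber over the generic point of $x$ is the affine line over the field $k(x)[u]/(P)$. Lemma \ref{lem:fib} gives (A1) and (A2). Since $\widetilde P$ is monic,
\[
f_*\OO_Z=\bigoplus_{0\leq i<d,\ j\geq0}\OO(-iA)\otimes L^{-j},
\]
and (A3) follows. Apply Proposition \ref{prop:admissible}.
\end{proof}

\subsection{Extensions}

\begin{lem}\label{lem:ext}
Let $E\in\mc T(Y)$ have slope $\mu\geq0$. Every class $\xi\in H^1(Y,E)$ vanishes on some refinement.
\end{lem}

\begin{proof}
Pullback along a refinement is fully faithful on $\mc T(Y)$, so it preserves simple objects. We can therefore treat one summand of $E$ at a time, and assume that $E$ is simple and $\xi\neq0$. Let $f\colon Z\to Y$ be the $E$-torsor of class $\xi$. It kills $\xi$, and it satisfies (A1) and (A2) because its fibers are affine spaces. It remains to check (A3).

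The sheaf $f_*\OO_Z$ is filtered by polynomial degree, with graded pieces $\Sym^nE^\vee$. Suppose that $\deg\lambda\leq0$ and that $f^*\lambda$ has a section of polynomial degree $n\geq1$. Its leading term is a nonzero section $\sigma$ of $\Sym^n\ov E^\vee\otimes\lambda$, which forces $\mu=\deg\lambda=0$. Contraction with $\sigma$ is a nonzero map
\[
\sigma'\colon\ov E\to\Sym^{n-1}\ov E^\vee\otimes\lambda .
\]
Up to sign, $\sigma'(\xi)$ is the obstruction to lifting $\sigma$ through the next step of the filtration, so $\sigma'(\xi)=0$.

Sums of line bundles of degree zero on $\ov Y$ form a semisimple abelian category, on which the additive functor $H^1$ is exact. Hence $\xi$ comes from the proper subobject $\ker\sigma'$ of $\ov E$. Exactness also shows that there is a smallest subobject from which $\xi$ comes. It is nonzero and $\Gamma$-stable, so it equals $\ov E$ because $E$ is simple. This is a contradiction.
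\end{proof}

\subsection{Stable bundles}
The degree defines slopes and stability for torsion-free sheaves on $Y$ and on $\ov Y$. We need the following theorem, due to Campana, Peternell and Toma, in the form \cite[Theorem 4.2]{GKP}. On a complex projective manifold, fix a numerical curve class that is nonnegative on effective divisors. Then the reflexive tensor product of two sheaves that are semistable for this class is semistable.

This applies to $\ov Y$. A smooth projective compactification of $\ov Y$ is simply connected, so its Picard group embeds in its group of numerical divisor classes. Restriction to $\ov Y$ followed by $\deg$ therefore defines a curve class that is nonnegative on effective divisors. Boundary divisors have degree zero, so a torsion-free sheaf is semistable exactly when its restriction to $\ov Y$ is. Semistability is unchanged by extension of scalars from $\ov F$ to $\mathbb C$.

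Let $\mc S$ be the category of $\Q$-graded reflexive sheaves on $\ov Y$ whose piece of index $\mu$ is semistable of slope $\mu$. The image of a map between semistable sheaves of the same slope has the same degree as its saturation. As nonzero effective divisors have positive degree, the two agree in codimension one. It follows that $\mc S$ is abelian. With the reflexive tensor product it is a Tannakian category over $\ov F$, and the stalk at each point of codimension at most one is a fiber functor.

\begin{prop}\label{prop:stable}
Let $E$ be a stable vector bundle on $Y$. There is a refinement $Y'\to Y$ such that the pullback of $E$ to $\ov{Y'}$ is a direct sum of line bundles.
\end{prop}

\begin{proof}
We first attach a reductive group scheme to $E$. The maximal destabilizing subsheaf of $\ov E$ is $\Gamma$-stable, so $\ov E$ is semistable. Its socle in $\mc S$ is also $\Gamma$-stable, so $\ov E$ is semisimple. The Tannakian subcategory that it generates is neutral \cite[6.20]{Del}. It is thus $\Rep(G)$ for an $\ov F$-group $G$, which is reductive because $\ov E$ corresponds to a faithful semisimple representation $V$.

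By Chevalley's theorem, $G$ is the stabilizer of a line in a tensor construction on $V$. This line corresponds to a subsheaf of the same construction on $\ov E$. Let $P$ be the scheme of isomorphisms $V\otimes\OO\to\ov E$ that carry the line to this subsheaf. Over each local ring of codimension at most one, $P$ is the $G$-torsor of isomorphisms between two fiber functors. After replacing $Y$ by a big open subset, we may assume that $P$ is a $G$-torsor over $\ov Y$. The cover $P/G^\circ$ is trivial, so $\OO(G/G^\circ)$ is a trivial representation. Hence $G$ is connected.

The group scheme $\underline{\mathrm{Aut}}_G(P)\subset\GL(\ov E)$ is the closure of its generic fiber, which is the stabilizer of all subobjects of all tensor constructions on $\ov E$. This description is $\Gamma$-invariant, so the group scheme descends to a reductive group scheme $\mc G$ over $Y$. Let $Z_0\to Y$ be the smooth affine scheme of pairs consisting of a maximal torus of $\mc G$ and a Borel subgroup containing it \cite[XXII, 5.8.3]{SGA3}. If $T\subset G$ is a maximal torus, then $\ov{Z_0}\cong P/T$. The pullback of $\ov E$ to $P/T$ is a sum of line bundles.

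The fibration $Z_0$ may fail (A2), so we twist it. The Dynkin diagram of $\mc G$ is constant over $\ov Y$. So $\Gamma$ acts on it, and hence on the Weyl group $W$ and on the weight lattice $\Pi$ of the root system. The group $W$ acts on $\ov{Z_0}$ by changing the Borel subgroup, compatibly with $\Gamma$. The Picard group of the geometric generic fiber $G/T$ is $\Pi$, with its natural actions of $W$ and $\Gamma$.

For each $\Gamma$-orbit $J$ of simple roots, let $w_J$ be the longest element of the corresponding parabolic subgroup of $W$, and let $\beta_J$ be the sum of the roots in $J$. The $\beta_J$ form a basis of $\Pi_\Q^\Gamma$. The element $w_J$ is fixed by $\Gamma$ and acts on this space as the reflection in $\beta_J$. A product of reflections in the vectors of a basis fixes no nonzero vector. Therefore $c=\prod_Jw_J$ lies in $W^\Gamma$ and fixes no nonzero element of $\Pi^\Gamma$.

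Choose a character $\chi\colon\Gamma\to\langle c\rangle$ whose restriction to the kernel of the action on $\Pi$ is surjective. One can use $F(\zeta_q)/F$ for a large prime $q$ congruent to $1$ modulo the order of $c$. Since $c$ is an automorphism of $Z_0$ over $Y$, we may twist $Z_0$ by $\chi$. We claim that the resulting fibration $f\colon Z\to Y$ is admissible.

Its geometric fibers are $G/T$, which is connected and simply connected and has only constant units. By Lemma \ref{lem:fib} and Hilbert's Theorem 90, condition (A1) holds and $\coker f^*$ embeds in $\Pi$ with the twisted action. An invariant element is fixed by $c$, by the choice of $\chi$, and then also by the untwisted action of $\Gamma$. It is therefore zero, which is (A2).

Finally, $f_*\OO_{\ov Z}$ is attached to the representation $\OO(G/T)$. This is the sum of the constants and of nontrivial irreducible representations of the adjoint group of $G$. The latter have dimension greater than one, and they give simple objects of $\mc S$ of slope zero. Such an object receives no nonzero map from a line bundle of degree $\geq0$. This proves (A3), and Proposition \ref{prop:admissible} completes the proof.
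\end{proof}

\subsection{Rationally connected varieties}
In the last operation new invariant line bundles do appear, and we have to choose their degrees.

\begin{prop}\label{prop:rc}
Let $V$ be a projective rationally connected variety over $F(Y)$. There is a refinement $Y'\to Y$ such that $V$ has an $F(Y')$-point.
\end{prop}

\begin{proof}
We may assume that $d=\dim V\geq1$. By resolution of singularities, $V$ is the generic fiber of a projective morphism of varieties $\pi\colon Z^+\to Y$. After passing to a big open subset of $Y$, it is flat. A projective rationally connected variety over $k((t))$, with $k$ algebraically closed of characteristic zero, has a rational point (\cite{GHS}; see \cite[Th\'eor\`eme 7.5]{CT}). Hence $\pi^*x$ has a component of multiplicity one for every prime divisor $x$ of $Y$. Keep one such component for each $x$. Remove from $Z^+$ the finitely many other components and the non-smooth locus of $\pi$. This leaves a fibration $f\colon Z\to Y$ with generic fiber $V$, for which every $f^{-1}(x)$ is irreducible.

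We have $f_*\OO_Z=\OO_Y$, so $\OO(\ov Z)=\ov F$ and $f^*$ is injective. Geometrically, $V$ is simply connected and its Picard group is free of finite rank. By Lemma \ref{lem:fib}, $\ov Z$ is simply connected and $\Lambda_Z/\Lambda_Y$ is a lattice. Lemma \ref{lem:tate}(2) extends the marking to a map $\rho\colon\Lambda_Z\to M$ with $\rho^*\alpha=e(Z)$.

Let $H$ be very ample on $Z^+$ and define $\varphi\colon\Lambda_Z\to\Z$ by $\varphi(L)=(L\cdot H^{d-1})_V$. This map is invariant and vanishes on $\Lambda_Y$. Since $m_1^*\alpha=0$, for every integer $n$ the map
\[
\rho_n(L)=\rho(L)+n\,\varphi(L)\,m_1
\]
also extends the marking and satisfies $\rho_n^*\alpha=e(Z)$. We claim that $\deg\circ\rho_n$ makes $Z$ a model for $n\gg0$. Proposition \ref{prop:change} then gives the required refinement, since $V$ has an $F(Z)$-point.

By invariance it suffices to check positivity on prime divisors of $Z$. The vertical ones are pullbacks from $Y$. A horizontal one $\Delta$ has $\varphi(\Delta)>0$, so it is enough to find a constant $C$, independent of $\Delta$, with
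\begin{equation}\label{eq:bound}
\deg\rho(\Delta)\geq-C\,\varphi(\Delta).
\end{equation}

Let $\Delta^+$ be the closure of $\Delta$ in $Z^+$, and put $N=(\Pic(Z^+)/\Pic(Y))\otimes\Q$. To $L\in N$ attach its numerical class on $V$ and the numbers $L\cdot B\cdot H^{d-1}$, where $B$ runs over the components of the reducible divisors $\pi^*x$ and the number is computed over the generic point of $x$. These data determine $L$. Indeed, if they vanish then $L$ is vertical, and it is a combination of the $\pi^*x$ by Zariski's lemma.

For $L=\Delta^+$, the numbers attached to the components of $\pi^*x$ are nonnegative, and their sum with multiplicities is $\varphi(\Delta)$. The numerical class of an effective divisor on $V$ is bounded by a constant times its $H$-degree. So the class of $\Delta^+$ in the finite-dimensional space $N$ has norm $O(\varphi(\Delta))$.

Now put $\delta(L)=\deg\pi_*(L\cdot H^d)/(H^d)_V$ for $L\in\Pic(Z^+)$. This function agrees with $\deg$ on $\Pic(Y)$ and is nonnegative on effective divisors. The difference $\deg\rho(L|_Z)-\delta(L)$ is therefore a linear form on $N$, and \eqref{eq:bound} follows.
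\end{proof}

\subsection{Limits of models}\label{sec:limit}

\begin{prop}\label{prop:tower}
There is a tower of refinements $\cdots\to Y_1\to Y_0=\mathbb P^1_F$ with the following properties, for every $n$.
\begin{enumerate}
\item[(T1)] The union of the lattices $\Lambda_{Y_N}$ is $M$.
\item[(T2)] Let $x$ be a prime divisor of $Y_n$ and $P\in k(x)[u]$ a nonconstant polynomial. On some $Y_N$, every component of the preimage of $x$ has degree one, and its function field contains a root of $P$.
\item[(T3)] Let $E\in\mc T(Y_n)$ have slope $\mu\geq0$, and let $U\subset Y_n$ be big. Every class in $H^1(U,E)$ vanishes on the preimage of $U$ in some $Y_N$.
\item[(T4)] Let $E$ be a vector bundle on a big open subset of $Y_n$. Its pullback to some $Y_N$ is either not stable or geometrically a sum of line bundles.
\item[(T5)] Every projective rationally connected variety over $F(Y_n)$ has a point over some $F(Y_N)$.
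\end{enumerate}
\end{prop}

\begin{proof}
Regard each instance of (T1)--(T5) as a task. Given a task posed on $Y_n$ and any refinement of $Y_n$, some further refinement completes it. For (T1) this is Proposition \ref{prop:change} with $\rho$ an inclusion. For (T3), (T4) and (T5) it is Lemma \ref{lem:ext}, Proposition \ref{prop:stable} and Proposition \ref{prop:rc}, after passing to a big open subset. For (T2), the preimage of $x$ is reduced and has at most $\deg x$ components. Finitely many applications of Lemma \ref{lem:factor} make all of them of degree one. They then remain prime on every refinement, and we apply Lemma \ref{lem:root} to each in turn.

Since $F$ is countable, each $Y_n$ poses only countably many tasks up to isomorphism. Number them when $Y_n$ is constructed. Fix a surjection $N\mapsto(n,j)$ from $\mathbb N$ to $\mathbb N^2$ with $n\leq N$, and let $Y_{N+1}\to Y_N$ complete the $j$th task of $Y_n$.
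\end{proof}

Fix such a tower. The functors $\mc T(Y_n)\to\mc T(Y_{n+1})$ are fully faithful. By (T1) and Lemma \ref{lem:tate}(3), we may identify
\begin{equation}\label{eq:Kt}
\varinjlim_n\mc T(Y_n)=\Kt_F,
\end{equation}
compatibly with slopes.

\subsection{The curve $X$}
Put $\mc K=\bigcup_nF(Y_n)$. If $x_n$ is a prime divisor of degree one on $Y_n$, its preimage $x_N$ on each later $Y_N$ is again a prime divisor of degree one. The maps between the rings $\OO_{Y_N,x_N}$ preserve uniformizers, so their union is a discrete valuation ring with fraction field $\mc K$. Let $|X|$ be the set of valuation rings obtained in this way. We write $\OO_x$ for the ring $x\in|X|$.

For any $m$, the ring $\OO_x\cap F(Y_m)$ is the local ring of a point of codimension at most one on $Y_m$, because the tower is flat. By (T2), a prime divisor of degree $d$ on $Y_m$ lies below exactly $d$ elements of $|X|$, all unramified over it. Hence every element of $\mc K^\times$ has finitely many zeros and poles on $|X|$, and its orders add up to zero. By (T2) again, each $\OO_x$ has an algebraically closed residue field.

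\begin{defn}
The ringed space $X$ consists of $|X|$ and a generic point $\eta$. Its nonempty open sets are the complements of finite subsets of $|X|$, and $\OO_X(U)=\bigcap_{x\in U\cap|X|}\OO_x$. Every closed point is given degree one.
\end{defn}

The space $X$ maps to every big open subset of every $Y_n$, and pullback preserves the degrees of bundles. Through \eqref{eq:Kt}, pullback defines an exact tensor functor $\mc V\colon\Kt_F\to\Bun(X)$.

\begin{lem}\label{lem:descend}
\begin{enumerate}
\item Every vector bundle, map of vector bundles, or short exact sequence of vector bundles on $X$ comes from a big open subset of some $Y_n$.
\item The functor $\mc V$ is fully faithful on objects of a fixed slope $\mu$, and sends them to semistable bundles of slope $\mu$. Every line bundle is in its essential image.
\item If $E\in\Kt_F$ has slope $\mu\geq0$, then $H^1(X,\mc V(E))=0$.
\end{enumerate}
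\end{lem}

\begin{proof}
A bundle of rank $r$ on $X$ is a family of $\OO_x$-modules $g_x\OO_x^r\subset\mc K^r$, with $g_x\in\GL_r(\mc K)$ and $g_x=1$ outside a finite set $S$. Take $n$ so large that the $g_x$ are defined over $F(Y_n)$ and each $x\in S$ lies above a prime divisor of degree one. The same matrices define a reflexive sheaf on $Y_n$, which is locally free on a big open subset and pulls back to the given bundle. Maps are matrices over $\mc K$. Their regularity, and exactness of a sequence, can be tested on $Y_n$ in codimension one, and every prime divisor lies below a point of $|X|$. This proves (1).

Maps of bundles and line bundles extend from big open subsets, and a sum of line bundles of the same degree on a model is semistable. So (2) follows from (1) and the remarks after Definition \ref{def:model}. Part (3) follows from (1) and (T3), since $H^1(X,\mc V(E))$ classifies extensions of $\OO$ by $\mc V(E)$.
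\end{proof}

\begin{thm}\label{thm:curve}
The ringed space $X$ is a complete curve over $F$ satisfying parts (1) and (3) of Theorem \ref{thm:main}.
\end{thm}

\begin{proof}
Fix $\infty\in|X|$, and put $U=X\smallsetminus\{\infty\}$ and $R=\OO_X(U)$. For a line bundle $L$, the flasque resolution $L_\eta\to\bigoplus_xL_\eta/L_x$ computes its cohomology. Let $S$ be a finite set of closed points of $U$. By Lemma \ref{lem:descend}, the line bundle $\OO(n|S|\infty-n\sum_{x\in S}x)$ has no $H^1$. This is an approximation property: some element of $\mc K$ is regular on $U\smallsetminus S$ and agrees to order $n$ with prescribed elements of $\mc K$ at the points of $S$.

It follows that the closed points $x\in U$ define distinct maximal ideals $\mathfrak p_x$ of $R$. Given $h\in\OO_x$, there is an element of $R$ that is a unit at $x$ and cancels the poles of $h$ on $U$. Hence $R_{\mathfrak p_x}=\OO_x$.

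Suppose that an ideal $I$ lies in no $\mathfrak p_x$. Take $0\neq g\in I$. By prime avoidance, some $h\in I$ is a unit at every zero of $g$ in $U$. Choose $a\in R$ close to $1/h$ at these zeros. Then $(1-ah)/g\in R$, so $1\in I$. Thus the $\mathfrak p_x$ are all the maximal ideals of $R$. The localizations are discrete valuation rings and each nonzero element lies in finitely many $\mathfrak p_x$, so $R$ is a Dedekind domain and $U=\Spec R$.

Two such open sets cover $X$. So $X$ is an integral regular noetherian scheme of dimension one. It is separated because distinct points have distinct valuation rings. We have already seen that it is complete and that its residue fields are algebraically closed. Lemma \ref{lem:descend}(2) gives $H^0(X,\OO)=F$.

The statement about rationally connected varieties is (T5). Over a field of characteristic zero, a hypersurface of degree at most $n$ in $\mathbb P^n$ receives a map from a smooth projective rationally connected variety, by Hogadi and Xu \cite{HX}. Hence $\mc K$ is $C_1$.
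\end{proof}

\section{The structure of $\Bun(X)$}

In this section we classify bundles on $X$, and then compare $X$ with the Weil group and with the local curves.

\subsection{Classification of vector bundles}

\begin{lem}\label{lem:stableX}
Every stable bundle on $X$ is isomorphic to $\mc V(E)$ for an object $E\in\Kt_F$ with a single slope.
\end{lem}

\begin{proof}
By Lemma \ref{lem:descend}, the bundle comes from a big open subset of some $Y_n$. Its pullback $E_N$ to each later stage is stable, since a destabilizing subsheaf would pull back to one on $X$. By (T4), some $\ov{E_N}$ is a sum of line bundles. The sum of the summands of largest degree is $\Gamma$-stable, so by stability all the summands have the same degree. Thus $E_N$ defines an object of $\mc T(Y_N)$.
\end{proof}

\begin{thm}\label{thm:class}
The functor $\mc V$ satisfies part (2) of Theorem \ref{thm:main}.
\end{thm}

\begin{proof}
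On a complete curve, every vector bundle has a filtration with stable quotients of non-increasing slopes. By Lemma \ref{lem:stableX}, these quotients have the form $\mc V(E_1),\dots,\mc V(E_r)$, starting with the subbundle. For $i<j$ the object $E_j^\vee\otimes E_i$ has slope $\geq0$, so
\[
\mathrm{Ext}^1(\mc V(E_j),\mc V(E_i))=H^1(X,\mc V(E_j^\vee\otimes E_i))=0 .
\]
The filtration therefore splits, and $\mc V$ is essentially surjective.

If $E=\bigoplus_\mu E_\mu$ is the slope decomposition, the $\mc V(E_\mu)$ are the graded pieces of the Harder--Narasimhan filtration of $\mc V(E)$. In particular, a semistable bundle comes from an object with a single slope. The remaining assertions follow from Lemma \ref{lem:descend}(2) and (3).
\end{proof}

This completes the proof of Theorem \ref{thm:main}. The rest of the paper uses only its statement.

\subsection{Classification of $G$-bundles}
We follow the Tannakian argument that Ansch\"utz \cite{Ans} gave in the local case.

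\begin{proof}[Proof of Theorem \ref{thm:G}(1) and (2)]
The set $H^1_{\et}(X,G)$ classifies exact $F$-linear tensor functors $\Rep(G)\to\Bun(X)$. Likewise $B(F,G)$ classifies such functors with values in $\Kt_F$ \cite{Iak}.

By Theorem \ref{thm:main}(2), the Harder--Narasimhan filtration is compatible with tensor products. Its associated graded is thus an $F$-linear tensor functor $\gr\colon\Bun(X)\to\Kt_F$, and $\gr\circ\mc V\cong\mathrm{id}$. The category $\Rep(G)$ is semisimple, so the composite of $\gr$ with a tensor functor on $\Rep(G)$ is exact. This proves injectivity.

For surjectivity, let $\omega\colon\Rep(G)\to\Bun(X)$ be given and put $\omega'=\mc V\circ\gr\circ\,\omega$. Both are filtered fiber functors, and their slopes have bounded denominators. Let $I$ be the sheaf of filtered tensor isomorphisms $\omega'\to\omega$ that induce the identity on graded pieces. Filtered fiber functors split fpqc-locally \cite{Zie}. So $I$ is a torsor under the group scheme $U$ of filtered tensor automorphisms of $\omega'$ that are trivial on graded pieces. By \cite[IV.2.1]{Saa}, $U$ has a finite filtration by normal subgroups whose quotients are the vector groups $\mc V(\gr^\mu\omega(\mathrm{Lie}\,G))$ with $\mu>0$. These have no $H^1$. Hence $I$ has a section and $\omega\cong\omega'$.

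For a finite constant group $G$ we have $B(F,G)=H^1(F,G)$, because the band is connected. So pullback $H^1(F,G)\to H^1_{\et}(X,G)$ is bijective for all finite $G$, which proves (2).
\end{proof}

We obtain a description of Kottwitz's set by double cosets, in the manner of Weil's description of bundles on an algebraic curve. Let $\mathbb A_X$ be the restricted product of the completions of $\mc K$ at the closed points of $X$.

\begin{cor}
For every connected reductive group $G$ over $F$ there is a bijection
\[
B(F,G)\cong G(\mc K)\backslash G(\mathbb A_X)/\textstyle\prod_xG(\wh\OO_x).
\]
\end{cor}

\begin{proof}
The field $\mc K$ is $C_1$, so every $G$-bundle is generically trivial by Steinberg's theorem \cite{Ste}. It is trivial over each $\wh\OO_x$ by Hensel's lemma. The double cosets classify the gluing data.
\end{proof}

\subsection{Comparison with the Weil group}

\begin{proof}[Proof of Theorem \ref{thm:G}(3)]
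The case $i=0$ follows from flat base change. For $i=1$, part (1) and Shapiro's lemma \cite{Kot} give
\[
\Pic(X_K)=B(F,\Res_{K/F}\Gm)=B(K,\Gm)=\Z[V_K]_0 .
\]
Let $j$ be the inclusion of the generic point of $X_K$. The function field of $X_K$ is $C_1$, and so are the fraction fields of its strictly henselian local rings. Hence $j_*\Gm$ has no higher cohomology. Neither has the sheaf of divisors, since the residue fields are algebraically closed. The divisor sequence now gives the vanishing for $i\geq2$.
\end{proof}

Kummer theory yields the following.

\begin{cor}
For every finite extension $K/F$ we have
\[
H^2_{\et}(X_K,\Q/\Z(1))=\ker\Big(\bigoplus_{w\in V_K}\Q/\Z\xrightarrow{\ \Sigma\ }\Q/\Z\Big),
\]
and $H^i_{\et}(X_K,\mu_n)=0$ for all $n$ and all $i>2$.
\end{cor}

\begin{rem}
Each archimedean place contributes a full copy of $\Q/\Z$ here, unlike in $\Br(K)$. The answer in degree two is the one that Deligne found for the Weil group of $K$. The vanishing in higher degrees holds even when $K$ has a real place, as it does for Clausen's Weil--Moore anima. See the introduction of \cite{Clausen} for both facts.
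\end{rem}

\subsection{Comparison with the local curves}
For a finite place $v$, let $X_v$ be a Fargues--Fontaine curve over $F_v$ attached to an algebraically closed perfectoid field. Then $H^0(X_v,\OO)=F_v$ and $\Pic(X_v)=\Z$ \cite{FF}. One could hope to realize the localization maps $B(F,G)\to B(F_v,G)$ as pullback along morphisms from $X_v$ to a global curve. For $G=\Gm$ the localization map is, up to sign, the coefficient $m\mapsto m_v$. This case already shows that no scheme with an ample line bundle can do so at all places.

\begin{prop}\label{prop:local}
Let $X'$ be a quasi-compact scheme with an ample line bundle, for instance a complete curve. Let $m\mapsto\OO(m)$ be an isomorphism $\Z[V_F]_0\to\Pic(X')$. Only finitely many places $v$ admit a morphism $g\colon X_v\to X'$ such that $\deg g^*\OO(m)=\pm m_v$ for all $m$.
\end{prop}

\begin{proof}
Let $\OO(m)$ be ample, and suppose that $g$ exists at a place with $m_v=0$. Choose $m'$ with $m'_v\neq0$. There is a section $s$ of a power of $\OO(m)$ whose nonvanishing locus meets the image of $g$ and trivializes $\OO(m')$. Then $g^*s$ is a nonzero section of a trivial line bundle on $X_v$, so it vanishes nowhere. Hence $g^*\OO(m')$ is trivial, a contradiction.
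\end{proof}

\begin{thebibliography}{BMD26}

\bibitem[Ans19]{Ans} J.~Ansch\"utz, \emph{Reductive group schemes over the Fargues--Fontaine curve}, Math. Ann. 374 (2019).

\bibitem[BMD26]{BMD} A.~Bertoloni Meli and P.~Dillery, \emph{A Tannakian description of the local Kaletha gerbe}, preprint, 2026.

\bibitem[Cla66]{Claborn} L.~Claborn, \emph{Every abelian group is a class group}, Pacific J. Math. 18 (1966).

\bibitem[Cla26]{Clausen} D.~Clausen, \emph{Weil--Moore anima}, arXiv:2605.11950.

\bibitem[CT11]{CT} J.-L.~Colliot-Th\'el\`ene, \emph{Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences}, in Arithmetic Geometry, Lecture Notes in Math. 2009, Springer, 2011.

\bibitem[CTS87]{CTS} J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, \emph{La descente sur les vari\'et\'es rationnelles, II}, Duke Math. J. 54 (1987).

\bibitem[Del90]{Del} P.~Deligne, \emph{Cat\'egories tannakiennes}, in The Grothendieck Festschrift II, Birkh\"auser, 1990.

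\bibitem[Far20]{Far} L.~Fargues, \emph{$G$-torseurs en th\'eorie de Hodge $p$-adique}, Compos. Math. 156 (2020).

\bibitem[FF18]{FF} L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).

\bibitem[FS21]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GHS03]{GHS} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem[GKP16]{GKP} D.~Greb, S.~Kebekus and T.~Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016), arXiv:1408.4308.

\bibitem[HX09]{HX} A.~Hogadi and C.~Xu, \emph{Degenerations of rationally connected varieties}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem[Iak22]{Iak} S.~Iakovenko, \emph{Representations of the Kottwitz gerbes}, arXiv:2205.06510.

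\bibitem[Kot14]{Kot} R.~Kottwitz, \emph{$B(G)$ for all local and global fields}, arXiv:1401.5728.

\bibitem[LH26]{LH} S.~D.~Li-Huerta, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $z$-adique globale}, arXiv:2602.04978.

\bibitem[Mer91]{Mer} A.~Merkurjev, \emph{Simple algebras and quadratic forms}, Izv. Akad. Nauk SSSR Ser. Mat. 55 (1991).

\bibitem[Mil07]{Mil} J.~S.~Milne, \emph{Quotients of Tannakian categories}, Theory Appl. Categ. 18 (2007).

\bibitem[Saa72]{Saa} N.~Saavedra Rivano, \emph{Cat\'egories tannakiennes}, Lecture Notes in Math. 265, Springer, 1972.

\bibitem[San81]{San} J.-J.~Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. 327 (1981).

\bibitem[Sch18]{Sch} P.~Scholze, \emph{$p$-adic geometry}, in Proceedings of the International Congress of Mathematicians, 2018.

\bibitem[SGA3]{SGA3} M.~Demazure and A.~Grothendieck, \emph{Sch\'emas en groupes III}, Lecture Notes in Math. 153, Springer, 1970.

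\bibitem[Ste65]{Ste} R.~Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).

\bibitem[Tat66]{Tate} J.~Tate, \emph{The cohomology groups of tori in finite Galois extensions of number fields}, Nagoya Math. J. 27 (1966).

\bibitem[Zie15]{Zie} P.~Ziegler, \emph{Graded and filtered fiber functors on Tannakian categories}, J. Inst. Math. Jussieu 14 (2015).

\end{thebibliography}

\end{document}
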